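\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\renewcommand{\phi}{\varphi}
\newcommand{\h}{{\sf h}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\one}{\mathbf 1}

\title[Stability for critical points of the Sobolev inequality]{Sharp stability for critical points of the Sobolev inequality under curvature dimension condition}
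\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative Struwe decomposition which is uniform over all $\RCD(N-1,N)$ spaces, for every real $N>2$ and any number of bubbles. If a non-negative function of bounded energy solves the Euler--Lagrange equation of the sharp Sobolev inequality up to an error $\delta$ in $H^{-1}$, then it is $C\delta^{1/N}$-close in $W^{1,2}$ to a sum of Aubin--Talenti bubbles built from distance functions. Its distribution function is $C\delta$-close to a superposition of those of spherical bubbles. The constant depends only on $N$ and on the energy. Both exponents are optimal, also among smooth metrics on the sphere when $N$ is an integer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns functions which almost solve the Euler--Lagrange equation of the sharp Sobolev inequality on a space with positive Ricci curvature. We describe all such non-negative functions of bounded energy, with optimal rates and with constants that do not depend on the space.

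Fix a real number $N>2$ and let $(\X,\sfd,\mm)$ be an $\RCD(N-1,N)$ space with $\mm(\X)=1$. The basic example, for which the results are already new, is a closed $N$-manifold with ${\rm Ric}\ge N-1$ and normalized volume. Set
\[
2^*\coloneqq\frac{2N}{N-2},\qquad p\coloneqq 2^*-1,\qquad q\coloneqq\frac{N-2}2,\qquad A\coloneqq\frac4{N(N-2)}.
\]
The Sobolev inequality of the round sphere holds on $\X$ \cite{Ilias,CM}:
\begin{equation}\label{eq:sob}
\|u\|_{2^*}^2\le \|u\|_H^2\coloneqq\int \big(A|\nabla u|^2+u^2\big)\,\d\mm,\qquad u\in W^{1,2}(\X).
\end{equation}
Its non-negative critical points solve, after normalization,
\begin{equation}\label{eq:EL}
Lu=u^p,\qquad L\coloneqq 1-A\Delta.
\end{equation}
On the sphere the positive solutions are the \emph{Aubin--Talenti bubbles}
\begin{equation}\label{eq:bubble}
U_{x,\mu}\coloneqq U_\mu(\sfd(x,\cdot)),\qquad U_\mu(r)\coloneqq\big(\mu\cos^2\tfrac r2+\mu^{-1}\sin^2\tfrac r2\big)^{-q},\qquad \mu\in(0,1].
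\end{equation}
The value $\mu=1$ gives the constant $1$. We use the same formula and name on $\X$. On any other closed $N$-manifold with ${\rm Ric}\ge N-1$, the only positive solution is $1$ \cite{Obata,GS,BVV}.

There are two stability questions attached to \eqref{eq:sob}.
\begin{enumerate}[label=\roman*)]
\item \emph{Almost extremizers}: what does $u$ look like if \eqref{eq:sob} is almost an equality?
\item \emph{Almost critical points}: what does $u\ge0$ look like if the error
\[
\Gamma(u)\coloneqq\|Lu-u^p\|_{H^{-1}}=\|u-L^{-1}(u^p)\|_H
\]
is small?
\end{enumerate}
For i), Nobili and Violo \cite{NV22,NV24} showed by compactness that $u$ is close to a multiple of a bubble. Fathi and Violo \cite{FV} obtained a sharp rate for the distribution of $u$. Both works use rearrangement, which gives no information on ii). An almost critical point may have energy far above the minimum and may split into several bubbles.

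On $\mathbb R^N$, equivalently on the sphere, question ii) is well understood. Struwe \cite{Struwe} proved that $u$ is close to a sum of bubbles. The sharp rate is $\Gamma(u)$ for one bubble (Ciraolo, Figalli and Maggi \cite{CFM}) and for $N\le5$ (Figalli and Glaudo \cite{FG}). With several bubbles it is $\Gamma(u)|\log\Gamma(u)|^{1/2}$ for $N=6$ and $\Gamma(u)^{p/2}$ for $N\ge7$ (Deng, Sun and Wei \cite{DSW}). Chen and Kim \cite{CK} treated the Yamabe equation on a fixed closed manifold, for any number of bubbles if $N\le5$ and for one bubble if $N\ge6$. Their results need non-degeneracy assumptions, and their constants depend on the manifold. We are not aware of any answer to ii), even a qualitative one, which is uniform under a lower Ricci bound.

The interaction of two bubbles is measured by
\[
\eps_{ij}\coloneqq\Big(\frac{\mu_i\mu_j}{R_{ij}^2}\Big)^q,\qquad R_{ij}\coloneqq\mu_i+\mu_j+\sfd(x_i,x_j).
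\]
Our first main result is the following.

\begin{theorem}[Quantitative Struwe decomposition on $\RCD(N-1,N)$ spaces]\label{thm:A}
For every $N>2$ and $E>0$ there is $C=C(N,E)$ with the following property. Let $(\X,\sfd,\mm)$ be an $\RCD(N-1,N)$ space with $\mm(\X)=1$, and let $u\in W^{1,2}(\X)$ satisfy $u\ge0$ and $\|u\|_H^2\le E$. Then there are an integer $0\le k\le E$, points $x_i\in\X$ and scales $\mu_i\in(0,1]$ such that
\begin{equation}\label{eq:A}
\Big\|u-\sum_{i=1}^kU_{x_i,\mu_i}\Big\|_H\le C\,\Gamma(u)^{1/N},\qquad \eps_{ij}\le C\,\Gamma(u)\quad\text{for }i\ne j.
\end{equation}
\end{theorem}

The space may be singular or collapsed, and no non-degeneracy is assumed. The exponent $1/N$ is worse than the Euclidean one, but it is optimal for every $N>2$. For integer $N$ it is optimal already for one bubble and smooth metrics of sectional curvature at least $1$ (Example 1 in Section \ref{sec:opt}).

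Following the point of view of \cite{FGS,FV}, one may instead compare distributions. The rate then becomes linear, in every dimension and for any number of bubbles. Let $\mm_N$ be the probability measure on $[0,\pi]$ proportional to $\sin^{N-1}(r)\,\d r$.

\begin{theorem}[Linear stability in distribution]\label{thm:B}
In Theorem \ref{thm:A} the bubbles can be chosen so that, for suitable weights $\theta_i\ge1$,
\begin{equation}\label{eq:B}
\int_0^\infty\Big|\mm(\{u>t\})-\sum_{i=1}^k\theta_i\,\mm_N(\{U_{\mu_i}>t\})\Big|\,t^p\,\d t\le C\,\Gamma(u).
\end{equation}
\end{theorem}

The rate is again optimal (Example 2). The weights cannot be dropped: on a smooth $N$-manifold $M$, a concentrating bubble has mass ${\rm Vol}(\mathbb S^N)/{\rm Vol}(M)$ in the limit. For $N\ge6$, estimate \eqref{eq:B} does not follow from the energy estimate of \cite{DSW} even on the sphere, since that estimate is not linear.

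With the normalization of \cite{FV} only one bubble occurs.

\begin{corollary}\label{cor}
Let $\X$ be as above and let $u\ge0$ satisfy $\|u\|_{2^*}=1$ and $\Gamma(u)\le1$. Then there are $x\in\X$ and $\mu\in(0,1]$ such that
\[
\|u-U_{x,\mu}\|_H\le C(N)\,\Gamma(u)^{1/N},\qquad W_1\big((u^{2^*})_\sharp\mm,(U_\mu^{2^*})_\sharp\mm_N\big)\le C(N)\,\Gamma(u).
\]
Moreover $\Gamma(u)^2\le\|u\|_H^2-1$.
\end{corollary}

\begin{remark}
The last inequality shows that almost extremizers are almost critical points. Hence Corollary \ref{cor} also gives a power rate in the theorem of \cite{NV24}; we do not claim that this rate is optimal for question i). If $\X$ is an Einstein $N$-manifold with ${\rm Ric}=N-1$, then \eqref{eq:EL} is the Yamabe equation. In these conformal classes, Theorems \ref{thm:A} and \ref{thm:B} cover several bubbles in dimension $N\ge6$, a case not treated in \cite{CK}, and the positive mass theorem is not used. Unlike in \cite{FV}, we do not track the dependence of the constants on $N$.
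\end{remark}

\medskip
\noindent\textbf{Strategy}
\medskip

The proofs in \cite{CFM,FG,DSW,CK} invert the equation linearized at a sum of bubbles. This cannot be done uniformly in our class: the bubbles \eqref{eq:bubble} need not be good approximate solutions, and the linearized operator can have small eigenvalues. We use neither this inversion nor compactness.

First we find bubbles $U_i$ which roughly dominate $u$, and we set $w_i=L^{-1}(\min\{u,\Lambda U_i\}^p)$. The point of this choice is that the equation for $\rho=u-\sum w_i$ has no term linear in $\rho$, so that $\rho$ is estimated by the Sobolev inequality alone.

Next we apply Obata's integral identity \cite{Obata} to each $w_i$. The curvature term and the interaction with less concentrated bubbles have the same sign in it. An induction on the scales, as in \cite{Bahri,FG,DSW}, then bounds the interactions by $\Gamma(u)$.

It remains to study one bubble at a time. We show that the $P$-function behind Obata's identity is almost constant. For this function see \cite{CFP}, and see \cite{CG} for a quantitative use of it in $\mathbb R^N$. The distribution is then identified by Stein's method, as was done for eigenfunctions in \cite{FGS}. The distance function is recovered by integrating a Hessian bound along geodesics, in the spirit of Cheeger and Colding \cite{CC}.

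\section{Useful background}

Integrals are taken with respect to $\mm$ unless stated otherwise. We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$. We assume that $\X={\rm supp}\,\mm$ and that $\X$ is not a point, a case in which the results are elementary.

\subsection{Spaces with curvature bounded from below}
The constants in this subsection depend only on $N$. By \cite{Sturm}, $\X$ is compact with diameter at most $\pi$, the ratio $\mm(B_r(x))/r^N$ is non-increasing, and
\begin{equation}\label{eq:BG}
\mm(B_r(x))\ge\mm_N([0,r])\gtrsim r^N\qquad\text{for }r\le\pi.
\end{equation}
The maximal operator $\mathcal M$ is therefore bounded on $L^2$. The local $(1,1)$-Poincar\'e inequality \cite{Rajala} and the usual telescoping give, for a.e.\ $y$ and all $r>0$,
\begin{equation}\label{eq:max}
\Big|u(y)-\fint_{B_r(y)}u\Big|\lesssim r\,\mathcal M|\nabla u|(y).
\end{equation}
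By \cite{JLZ}, the kernel ${\sf p}_t$ of the heat semigroup $\h_t$ satisfies
\begin{equation}\label{eq:heat}
\frac{e^{-\sfd(x,y)^2/3t}}{\mm(B_{\sqrt t}(x))}\lesssim{\sf p}_t(x,y),\qquad {\sf p}_t(x,y)+\sqrt t\,|\nabla_x{\sf p}_t(x,y)|\lesssim\frac{e^{-\sfd(x,y)^2/5t}}{\mm(B_{\sqrt t}(x))}.
\end{equation}
In particular
\begin{equation}\label{eq:heat2}
|\nabla\h_tf|\lesssim t^{-1/2}\h_{2t}|f|,\qquad \h_t|f|(y)\lesssim\h_{4t}|f|(x)\quad\text{if }\sfd(x,y)\le2\sqrt t.
\end{equation}

\subsection{Second order calculus}\label{sec:calc}
A \emph{test function} is a Lipschitz function $v$ with $\Delta v\in W^{1,2}(\X)$. We use the following facts from \cite{Savare,Gigli}. Smooth functions of test functions are test functions. A test function $v$ has a Hessian in $L^2$, and $|\nabla v|^2\in W^{1,2}(\X)$ with $\nabla|\nabla v|^2=2\,\Hess v(\nabla v)$. Finally, $\boldsymbol\Gamma_2(v)=\frac12\boldsymbol\Delta|\nabla v|^2-\langle\nabla v,\nabla\Delta v\rangle\mm$ is a finite measure.

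Let ${\sf g}$ be the metric tensor and let $n$ be the local dimension. Han \cite[Section 3]{Han} proved that $n\le N$ and
\[
\boldsymbol\Gamma_2(v)\ge\Big((N-1)|\nabla v|^2+|\Hess v|^2+\frac{({\rm tr}\,\Hess v-\Delta v)^2}{N-n}\Big)\mm .
\]
Where $n=N$, one has ${\rm tr}\,\Hess v=\Delta v$ and the last term is omitted. Completing the square gives
\begin{equation}\label{eq:D}
\mathcal D\coloneqq\boldsymbol\Gamma_2(v)-\Big(\frac{(\Delta v)^2}N+(N-1)|\nabla v|^2\Big)\mm\ \ge\ \Big|\Hess v-\frac{\Delta v}N{\sf g}\Big|^2\mm .
\end{equation}

Fix $x\in\X$ and let $r=\sfd(x,\cdot)$. Almost every $y$ is joined to $x$ by a unique geodesic $\lambda\mapsto\gamma_\lambda(y)$, with $\gamma_0(y)=x$ and $\gamma_1(y)=y$. The measure contraction property holds \cite{Sturm,GRS}:
\begin{equation}\label{eq:MCP}
(\gamma_\lambda)_\sharp\mm\le\lambda^{-N}\mm.
\end{equation}
The restrictions of these geodesics to $[\lambda,1]$ thus form an optimal geodesic test plan. The differentiation formulas of \cite[Theorems 1.1 and 1.2]{GT} and Fubini's theorem give the following, for a.e.\ $y$. Along the geodesic parametrized by arclength, a given $f\in W^{1,2}(\X)$ agrees a.e., and at the endpoint $y$, with a function that is locally absolutely continuous on $(0,r(y)]$. Its derivative is $f'=\langle\nabla f,\nabla r\rangle$. If $f$ is a test function, the same holds for $f'$, and $f''=\Hess f(\nabla r,\nabla r)$.

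\subsection{Bubbles and the Green operator}
Put
\[
G\coloneqq L^{-1}=\int_0^\infty e^{-t}\h_{At}\,\d t,\qquad G_1\coloneqq\int_0^\infty e^{-t}t^{-1/2}\h_{2At}\,\d t .
\]
These operators are symmetric and have positive kernels. By \eqref{eq:heat2} and by duality from \eqref{eq:sob},
\begin{equation}\label{eq:dual}
|\nabla Gf|\lesssim G_1|f|,\qquad\|Gf\|_H\le\|f\|_{2^*/p}.
\end{equation}
By \eqref{eq:BG} and \eqref{eq:heat}, the kernels of $e^{-t}\h_{At}$ and $e^{-t}\h_{2At}$ are at most $Ct^{-N/2}e^{-\sfd^2/Ct}$. Using also $\h_t1=1$, we get for every Borel set $S$
\begin{equation}\label{eq:Gup}
G(x,y)\lesssim\sfd(x,y)^{2-N},\quad G_1(x,y)\lesssim\sfd(x,y)^{1-N},\quad G\one_S\lesssim\mm(S)^{2/N},\quad G_1\one_S\lesssim\mm(S)^{1/N}.
\end{equation}

We call $(x_0,\mu)\in\X\times(0,1]$ \emph{$D$-admissible} if $\mm(B_\mu(x_0))\le D\mu^N$. To such a pair we attach
\[
U\coloneqq U_{x_0,\mu},\qquad R\coloneqq\mu+\sfd(x_0,\cdot),\qquad\nu\coloneqq U^{2^*}\mm,\qquad\mathcal Kh\coloneqq\frac{G(U^ph)}U.
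\]
For the rest of this section constants may also depend on $D$. We have $U\approx\mu^qR^{-2q}$, and $\mm(\{R\le t\})\lesssim t^N$ for all $t>0$. Summing over dyadic annuli gives $\nu(\X)\approx1$ and
\begin{equation}\label{eq:ints}
\nu(\{R>t\})\lesssim\Big(\frac\mu t\Big)^N,\qquad\int_{\{R\ge t\}}U^p\lesssim\mu^q\Big(\frac\mu t\Big)^2,\qquad\int RU^p\lesssim\mu^{q+1}.
\end{equation}
We write $\beta\coloneqq N/(N-2)=2^*/2$.

\begin{lemma}\label{lem:green}
Let $(x_0,\mu)$ be $D$-admissible.
\begin{enumerate}[label=\roman*)]
\item $GF\gtrsim U\int UF$ for all $F\ge0$.
\item If $0\le f\le\lambda U$, then $G(f^p)\lesssim\|f\|_{2^*}^{p-1}\lambda U$. In particular $G(U^p)\approx U$.
\item $\mathcal K$ maps $L^r(\nu)$ to $L^{r'}(\nu)$ with norm $\lesssim1$ whenever $0\le\frac1r-\frac1{r'}\le\frac1N$ and $r,r'\in[1,\infty]$.
\item $G_1(U^p)\lesssim U/R$ and $G_1(RU^p)\lesssim U$.
\end{enumerate}
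\end{lemma}

\begin{proof}
Let $s=R(x)+R(y)$. Integrating the lower bound in \eqref{eq:heat} over $t\in[s^2,2s^2]$ gives $G(x,y)\gtrsim s^{-2q}$. Since $\mu s\le2R(x)R(y)$, we get $G(x,y)\gtrsim U(x)U(y)$, which is i).

Fix $x$ and let $B=B_{R(x)/2}(x)$. On $B$ we have $R\approx R(x)$, and $\mm(B)\lesssim R(x)^N$. For $y\notin B$ we have $\sfd(x,y)\ge\frac13\max\{R(x),R(y)\}$. Splitting the integrals accordingly and using \eqref{eq:Gup}, we find at $x$
\[
G_1(U^p)\lesssim RU^p+\mu^qR^{1-N},\qquad G_1(RU^p)\lesssim R^2U^p+\mu^qR^{2-N}.
\]
As $U^{p-1}R^2\lesssim1$, this proves iv).

With respect to $\nu$, the operator $\mathcal K$ has the symmetric kernel $\mathcal K(x,y)=G(x,y)/(U(x)U(y))$. We claim that
\begin{equation}\label{eq:weak}
\mathcal K\one_S(x)\lesssim\nu(S)^{2/N}\qquad\text{for every Borel set }S.
\end{equation}
If $S\subset B$, then \eqref{eq:Gup} bounds the left side by $CU(x)^{p-1}\mm(S)^{2/N}\approx\nu(S)^{2/N}$. Off $B$ we have $\mathcal K(x,\cdot)\lesssim(R/\mu)^{2q}$. This function is bounded in $L^{\beta,\infty}(\nu)$ by \eqref{eq:ints}, and $1-1/\beta=2/N$. The claim follows.

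By \eqref{eq:weak}, $\mathcal K(x,\cdot)$ is bounded in $L^{\beta,\infty}(\nu)$, hence in $L^{N/(N-1)}(\nu)$. Young's inequality for integral operators gives iii). Finally, for $f$ as in ii), Chebyshev's inequality gives $\nu(\{f>tU\})^{2/N}\le(\|f\|_{2^*}/t)^{p-1}$. Therefore
\[
\frac{G(f^p)}U=\int_0^\lambda pt^{p-1}\mathcal K\one_{\{f>tU\}}\,\d t\lesssim\lambda\|f\|_{2^*}^{p-1}.\qedhere
\]
\end{proof}

When several pairs $(x_i,\mu_i)$ are present we write $U_i,R_i,\nu_i$. We fix an exponent $s_0$ with $1<s_0<\min\{2,\beta\}$.

\begin{lemma}\label{lem:two}
For any two pairs, $U_j\gtrsim\eps_{ij}U_i$. If both are $D$-admissible, then
\begin{equation}\label{eq:two}
\int\Big(\frac{U_j}{U_i}\Big)^{s_0}\d\nu_i\lesssim\eps_{ij}^{s_0},\qquad\int U_i^pU_j\lesssim\eps_{ij},\qquad\int\min\{U_i,U_j\}^{2^*}\lesssim\eps_{ij}^\beta.
\end{equation}
\end{lemma}

\begin{proof}
We have $U_j/U_i\approx(\mu_j/\mu_i)^q(R_i/R_j)^{2q}$ and $R_j\le R_i+R_{ij}\le2R_iR_{ij}/\mu_i$. This gives the first claim. All of \eqref{eq:two} follows by integration from
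\[
\nu_i(\{U_j>tU_i\})\lesssim(\eps_{ij}/t)^\beta,\qquad t>0.
\]
Where $R_j\ge R_{ij}/2$ we have $U_j/U_i\lesssim\eps_{ij}(R_i/\mu_i)^{2q}$, and \eqref{eq:ints} gives this bound. Elsewhere $R_i\approx R_{ij}$, and $U_j>tU_i$ forces $R_j\lesssim(\mu_j/\mu_i)^{1/2}R_{ij}t^{-1/2q}$. The $\nu_i$-measure of that set is at most
\[
C\mu_i^NR_{ij}^{-2N}\cdot(\mu_j/\mu_i)^{N/2}R_{ij}^Nt^{-\beta}=C(\eps_{ij}/t)^\beta.\qedhere
\]
\end{proof}

\section{Functions comparable to one bubble}

\begin{definition}
A function $w\in W^{1,2}(\X)$ is a \emph{$D$-profile at $(x_0,\mu)$} if $(x_0,\mu)$ is $D$-admissible, $D^{-1}U\le w\le DU$, and
\[
Lw=Kw^p\qquad\text{with }K\in W^{1,2}(\X),\quad0\le K\le D.
\]
\end{definition}

In this section $w$ is a $D$-profile and constants depend only on $N$ and $D$.

\subsection{Obata's identity}
By Lemma \ref{lem:green} iv) we have $|\nabla w|\lesssim U/R$, so $w$ is a test function. Define
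\[
v\coloneqq w^{-1/q},\qquad z\coloneqq\frac1v,\qquad P\coloneqq\frac{|\nabla v|^2+v^2+1}{2v},\qquad g\coloneqq\frac{(K-1)z}2,\qquad\tilde\mm\coloneqq w^{2^*}\mm=v^{-N}\mm .
\]
For a bubble the function $P$ is constant, equal to $\frac12(\mu+\mu^{-1})$. The equation for $w$ reads $\frac2Nv\Delta v-|\nabla v|^2+v^2=K$, that is,
\begin{equation}\label{eq:veq}
\Delta v=N(P-v+g),\qquad Y\coloneqq v^N{\rm div}(v^{-N}\nabla v)=N(z-P+g).
\end{equation}
We will also use the tensor ${\sf S}\coloneqq\Hess v-(P-v){\sf g}$. It satisfies
\begin{equation}\label{eq:S}
\nabla P=z\,{\sf S}(\nabla v),\qquad{\sf S}=\Big(\Hess v-\frac{\Delta v}N{\sf g}\Big)+g\,{\sf g}.
\end{equation}
The bounds on $w$ become
\begin{equation}\label{eq:vb}
v\approx R^2/\mu,\qquad|\nabla v|\lesssim R/\mu,\qquad P+|\Delta v|+|Y|\lesssim1/\mu.
\end{equation}

\begin{lemma}\label{lem:obata}
For every Lipschitz function $\phi$, with $\mathcal D$ as in \eqref{eq:D},
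\begin{equation}\label{eq:obata}
\int w^2\langle\nabla P,\nabla\phi\rangle+\int\phi\,v^{1-N}\d\mathcal D=\frac12\int(K-1)\big(N\langle\nabla v,\nabla\phi\rangle+(N-1)Y\phi\big)\,\d\tilde\mm .
\end{equation}
In particular $\int(K-1)Y\,\d\tilde\mm\ge0$.
\end{lemma}

\begin{proof}
The identities below hold between measures. From $2vP=|\nabla v|^2+v^2+1$ and \eqref{eq:veq},
\begin{align*}
\boldsymbol\Delta(vP)&=\boldsymbol\Gamma_2(v)+\langle\nabla v,\nabla\Delta v\rangle+v\Delta v+|\nabla v|^2\\
&=\mathcal D+(P+g)\Delta v+N\langle\nabla v,\nabla(P+g)\rangle.
\end{align*}
Hence $v\boldsymbol\Delta P-(N-2)\langle\nabla v,\nabla P\rangle=\mathcal D+g\Delta v+N\langle\nabla v,\nabla g\rangle$. Multiplying by $v^{1-N}$ and using $w^2=v^{2-N}$ gives
\[
{\rm div}\big(w^2\nabla P-Ngv^{1-N}\nabla v\big)=v^{1-N}\mathcal D-(N-1)gv^{1-N}Y.
\]
Since $gv^{1-N}=\frac12(K-1)v^{-N}$, this is \eqref{eq:obata}. The last claim is the case $\phi=1$.
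\end{proof}

\subsection{Improving the error}
An error that is small in $L^1$ can be made small in $L^\infty$.

\begin{lemma}\label{lem:reg}
Suppose that $\int|K-1|\,\d\nu\le\delta$. Then there is a $D'$-profile $\tilde w$ at $(x_0,\mu)$, with $D'=D'(N,D)$, whose coefficient $\tilde K$ satisfies
\[
\|\tilde K-1\|_\infty+\int U^p|w-\tilde w|+\|w-\tilde w\|_H^2\lesssim\delta.
\]
\end{lemma}

\begin{proof}
Let $n=\lceil N\rceil$. Put $f_0=w$ and $f_{l+1}=G(f_l^p)$ for $l<n$. By Lemma \ref{lem:green}, $f_l\approx U$. Let $h_l=|Lf_l-f_l^p|/U^p$. Then
\[
h_0\lesssim|K-1|,\qquad|f_{l+1}-f_l|\le U\mathcal Kh_l,\qquad h_{l+1}=|f_l^p-f_{l+1}^p|/U^p\lesssim\mathcal Kh_l.
\]
By Lemma \ref{lem:green} iii), $\|h_l\|_{L^1(\nu)}\lesssim\delta$ for all $l$, and $\|h_n\|_\infty\lesssim\delta$. It follows that $\int U^p|f_{l+1}-f_l|\lesssim\delta$. Also
\[
\|f_{l+1}-f_l\|_H^2=\int(f_l^p-Lf_l)(f_{l+1}-f_l)\lesssim\int h_l\,\d\nu\lesssim\delta.
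\]
Take $\tilde w=f_n$, for which $\tilde K=(f_{n-1}/f_n)^p$.
\end{proof}

\subsection{Stability for one bubble}
Let $\mathcal F$ be the class of $\Phi\in C^1([0,\infty))$ with $\Phi(0)=0$ and $|\Phi'(t)|\le t^p$.

\begin{proposition}\label{prop:one}
Suppose that $|K-1|\le\delta\le\frac12$, and set $\theta=\int w^{2^*}$. There are $x\in\X$ and $\ell\in(0,1]$, with $\ell\approx\mu$ and $\sfd(x,x_0)\lesssim\mu$, such that
\begin{equation}\label{eq:one}
\sup_{\Phi\in\mathcal F}\Big|\int\Phi(w)\,\d\mm-\theta\int\Phi(U_\ell)\,\d\mm_N\Big|\lesssim\delta,\qquad\|w-U_{x,\ell}\|_H\lesssim\delta^{1/N}.
\end{equation}
\end{proposition}

\begin{proof}
Let $x$ be a minimum point of $v$, and put
\[
a={\rm ess\,sup}\,P,\qquad b=\sqrt{a^2-1},\qquad\ell=a-b,\qquad\sigma(t)=2at-t^2-1=(t-\ell)(\ell^{-1}-t).
\]
Note that $P\ge\frac12(v+z)\ge1$. Together with \eqref{eq:vb} this gives $a\approx1/\mu$, $\ell\approx\mu$ and $\sfd(x,x_0)\lesssim\mu$. Moreover
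\begin{equation}\label{eq:sigma}
|\nabla v|^2=\sigma(v)-2v(a-P),\qquad z^2|\nabla v|^2=\sigma(z)-2z(a-P),
\end{equation}
so $v$ and $z$ take values in $[\ell,\ell^{-1}]$. As $x$ and $\ell$ do not depend on $\delta$, we may assume $\delta>0$.

\smallskip
\noindent\textsc{Step 1}: \emph{if $b\ge\delta$, then}
\begin{equation}\label{eq:Pconst}
\int(a-P)\,\d\tilde\mm\lesssim\delta b.
\end{equation}
We have $|z-P|\le2b$ and $|g|\le\delta a\le2b$, so $|Y|\lesssim b$. We also have $|\nabla v|\lesssim bR$. For $b\le1$ this follows from $|\nabla v|^2\le\sigma(v)\le b^2$ and $R\approx1$. For $b>1$ it follows from \eqref{eq:vb}.

Let $F\ge0$ be bounded and apply \eqref{eq:obata} with $\phi=GF/w$. We have $R|\nabla\phi|+\phi\lesssim(RG_1F+GF)/U$. Using $\mathcal D\ge0$, the symmetry of $G$ and $G_1$, and Lemma \ref{lem:green}, we get
\[
\int w^2\langle\nabla P,\nabla\phi\rangle\le C\delta b\int(RG_1F+GF)U^p\le C\delta b\int wF.
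\]
Define $\Pi h=G(Kw^ph)/w$, so that $\Pi1=1$. By the product rule,
\[
A\int w^2\langle\nabla P,\nabla\phi\rangle=\langle wP,w\phi\rangle_H-\langle w,wP\phi\rangle_H=\int(P-\Pi P)\,wF.
\]
Since $F$ is arbitrary, $P\le\Pi P+C\delta b$ almost everywhere. Lemma \ref{lem:green} i) and $K\ge\frac12$ now give
\[
a-P\ge\Pi(a-P)-C\delta b\ge c\int(a-P)\,\d\tilde\mm-C\delta b.
\]
The essential infimum of the left side is zero, and \eqref{eq:Pconst} follows.

\smallskip
\noindent\textsc{Step 2}: \emph{the distribution.}
Let $\varpi$ be the probability measure on $[\ell,\ell^{-1}]$ proportional to $\sigma^{q}\,\d t$, or the Dirac mass at $1$ if $b=0$. We claim that, for $\phi\in C^1((0,\infty))$ with $|\phi|\le1$ and $|t\phi'(t)|\le1$,
\begin{equation}\label{eq:stein}
\Big|\int\phi(z)\,\d\tilde\mm-\theta\int\phi\,\d\varpi\Big|\lesssim\delta.
\end{equation}
Put $F=\phi-\int\phi\,\d\varpi$. On $[\ell,\ell^{-1}]$ we have $|F|\lesssim\min\{1,\log(\ell^{-2})\}\lesssim b/a$. So we may assume $b\ge\delta$.

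The function $\chi(t)=\sigma(t)^{-N/2}\int_\ell^t\sigma^qF$ solves $\sigma\chi'+N(a-t)\chi=F$. For $t\le a$ it can be written as
\[
\chi(t)=\frac1{\ell^{-1}-t}\int_0^1\lambda^q\Big(\frac{\ell^{-1}-\tau}{\ell^{-1}-t}\Big)^qF(\tau)\,\d\lambda,\qquad\tau=\ell+\lambda(t-\ell).
\]
For $t\ge a$ the same formula holds with $\ell$ and $\ell^{-1}$ exchanged, because $\int F\,\d\varpi=0$. In both cases the differences in the fractions have modulus between $b$ and $2b$, and $\tau\ge\lambda t$. In particular $|\partial_tF(\tau)|\le1/t$. Therefore $\chi\in C^1([\ell,\ell^{-1}])$ and
\[
|\chi|\lesssim\frac1a,\qquad|\chi'(t)|\lesssim\frac1{ab}+\frac1{bt}\lesssim\frac1{bt}.
\]
Integration by parts gives $\int\chi(z)Y\,\d\tilde\mm=\int\chi'(z)z^2|\nabla v|^2\,\d\tilde\mm$. By \eqref{eq:veq} and \eqref{eq:sigma}, this means
\[
\int F(z)\,\d\tilde\mm=\int\Big[\big(2z\chi'(z)+N\chi(z)\big)(a-P)+N\chi(z)g\Big]\d\tilde\mm .
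\]
By \eqref{eq:Pconst} and $|g|\le\delta a$, the right side is $O(\delta)$. This proves \eqref{eq:stein}.

Let $V(r)=a-b\cos r$, so that $U_\ell=V^{-q}$. If $b>0$, the law of $V$ under $\mm_N$ is $\varpi$. Since $\sigma(1/t)=\sigma(t)/t^2$, the law of $1/V$ under $V^{-N}\mm_N$ is $\varpi$ as well. This is also clear if $b=0$. Given $\Phi\in\mathcal F$, the function $\phi(t)=t^{-N}\Phi(t^q)$ satisfies $|\phi|+|t\phi'|\lesssim1$. For this $\phi$, \eqref{eq:stein} is the first estimate in \eqref{eq:one}.

\smallskip
\noindent\textsc{Step 3}: \emph{estimates near $x$.}
Changing the constants, we may assume $x_0=x$. Put
\[
r=\sfd(x,\cdot),\qquad\eta=\delta^{1/N},\qquad t_0=\eta\mu,\qquad\psi=v-V(r),\qquad Q=\nabla\psi.
\]
We claim that
\begin{equation}\label{eq:init}
|Q|+\mu^{-1}|\psi|+\mu|P-a|\lesssim\eta\qquad\text{a.e.\ in }B_{2t_0}(x).
\end{equation}
Let $v_0=v(x)\ge\ell$ and $\alpha=\min\{1,\log(v_0/\ell)\}$. By approximation, \eqref{eq:stein} applies to $\phi(t)=\min\{1,\log_+(v_0t)\}$. This function vanishes on the range of $z$. It is at least $\alpha/2$ on $[e^{-\alpha/2}\ell^{-1},\ell^{-1}]$. That interval has length $\gtrsim\alpha b$, so its $\varpi$-measure is $\gtrsim\alpha^{N/2}$. Hence $\alpha\lesssim\delta^{2/(N+2)}\le\eta$. Since $v_0\approx\ell$, we obtain $v_0-\ell\lesssim\eta\mu$.

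Next let $f=v-v_0\ge0$ and $t=t_0^2$. Write $f=\h_tf-\int_0^t\h_s\Delta f\,\d s$, and recall that $|\Delta f|\lesssim1/\mu$ and $f(x)=0$. By \eqref{eq:heat2}, in $B_{2t_0}(x)$ we have
\[
|\nabla v|\lesssim t^{-1/2}\h_{8t}f(x)+\sqrt t/\mu\lesssim\sqrt t/\mu=\eta.
\]
In this ball we therefore have $|v-\ell|\lesssim\eta\mu$, and also $|V(r)-\ell|\lesssim\eta\mu$ and $|V'(r)|\lesssim\eta$. As $a=\frac12(\ell+\ell^{-1})$, claim \eqref{eq:init} follows.

\smallskip
\noindent\textsc{Step 4}: \emph{integration along geodesics.}
Let $e=|{\sf S}|$. By \eqref{eq:D}, \eqref{eq:S} and \eqref{eq:obata} with $\phi=1$, we have $\int v^{1-N}e^2\lesssim\delta/\mu$. Thus
\begin{equation}\label{eq:eball}
\int_{B_s(x)}e^2\lesssim\delta\mu^{-N}(\mu+s)^{2N-2}\qquad\text{for all }s>0.
\end{equation}
We now differentiate along the unit speed geodesic from $x$ to a.e.\ $y$, as in Section \ref{sec:calc}. We have $|Q|^2=|\nabla v|^2-2V'v'+(V')^2$ and $V''=a-V$. Using \eqref{eq:S} and \eqref{eq:vb}, we find
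\[
\psi'=\langle Q,\nabla r\rangle,\qquad\tfrac12\big(|Q|^2+\psi^2\big)'={\sf S}(Q,\nabla r)+(P-a)\psi',\qquad|P'|\lesssim\frac e{\mu+r}.
\]
In particular $(|Q|^2+\psi^2)^{1/2}$ grows at rate at most $e+|P-a|$. Define
\[
\Theta(y)=\eta+\mu\int_{t_0}^{\max\{t_0,r(y)\}}\frac e{\mu+s}\,\d s,
\]
where the integral is taken along the geodesic. We start at a time in $(t_0,2t_0)$, use \eqref{eq:init}, and integrate the inequalities for $P$, $Q$ and $\psi$ in turn. This gives
\[
|P-a|\lesssim\Theta/\mu,\qquad|Q|\lesssim R\Theta/\mu,\qquad|\psi|\lesssim R^2\Theta/\mu\qquad\text{a.e.\ in }\X.
\]
Both $v$ and $V(r)$ are comparable to $R^2/\mu$ and have gradient $\lesssim R/\mu$. Consequently
\begin{equation}\label{eq:ptw}
|w-U_{x,\ell}|+R\,|\nabla(w-U_{x,\ell})|\lesssim U\min\{1,\Theta\}.
\end{equation}

Let $t\ge\mu$. For $y\in B_t(x)$, the substitution $s=\lambda r(y)$ gives
\[
\Theta(y)-\eta\le\mu\int_{t_0/t}^1\frac{t\,e(\gamma_\lambda(y))}{\mu+\lambda t}\,\d\lambda.
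\]
By Minkowski's inequality, \eqref{eq:MCP} and \eqref{eq:eball},
\[
\|\Theta-\eta\|_{L^2(B_t(x))}\lesssim\sqrt\delta\,\mu^{-q}t^{N/2}\int_{t_0}^ts^{-N/2}(\mu+s)^{N-2}\,\d s\lesssim\sqrt\delta\,t^{N/2}\big(\eta^{-q}+(t/\mu)^q\big).
\]
Now $\sqrt\delta\,\eta^{-q}=\eta$, so $\int_{B_t(x)}\Theta^2\lesssim t^N(\eta^2+\delta(t/\mu)^{2q})$. Summing \eqref{eq:ptw} over $B_\mu(x)$ and the annuli of radii $t=2^j\mu$, we conclude that
\[
\|w-U_{x,\ell}\|_H^2\lesssim\sum_{j\ge0}2^{-2qj}\min\{1,\eta^2+\delta2^{2qj}\}\lesssim\eta^2+\delta\log(1/\delta)\lesssim\eta^2.\qedhere
\]
\end{proof}

\section{Quantitative stability with any number of bubbles}

In the next two subsections $u\ge0$ and $\|u\|_H^2\le E$. Given $k$ pairs $(x_i,\mu_i)$ and $\Lambda\ge1$, we set
\[
T_i=\min\{u,\Lambda U_i\},\qquad w_i=G(T_i^p),\qquad\Omega=\{u>\Lambda\max_iU_i\},\qquad\eps=\max_{i\ne j}\eps_{ij}.
\]
An empty maximum is zero.

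\subsection{Locating the bubbles}
The following lemma does not use the equation. Its first step is a variant of Hedberg's argument \cite{Hedberg}. Let $\kappa=4^{-1/(p-1)}$.

\begin{lemma}\label{lem:loc}
There are $D$ and $k_0$, depending only on $N$ and $E$, with the following property. For every non-increasing $\omega:[1,\infty)\to(0,1)$ there is $\Lambda_*=\Lambda_*(N,E,\omega)$ such that, for every $u$ as above, one can find $k\le k_0$ pairs that are $D$-admissible and $\Lambda\in[1,\Lambda_*]$ with
\begin{equation}\label{eq:loc}
\|u\one_\Omega\|_{2^*}\le\kappa,\qquad D^{-1}U_i\le w_i\le\frac\Lambda{2k}U_i,\qquad\eps\le\omega(\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
\textsc{Step 1}: \emph{a first family.}
Let $\tau\in(0,1)$ be a small number, to be fixed in terms of $N$ and $E$. Consider
\[
\mathcal C=\Big\{(y,r)\in\X\times(0,1]:\ \fint_{B_r(y)}u>\tau r^{-q}\Big\}.
\]
By H\"older's inequality, every pair in $\mathcal C$ is $(\sqrt E/\tau)^{2^*}$-admissible. For $(y,r)\in\mathcal C$ put
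\[
Z(y,r)=B_r(y)\cap\{\tfrac\tau2r^{-q}<u\le Mr^{-q}\}.
\]
The integral of $u$ over $\{u>Mr^{-q}\}$ is at most $M^{-p}E^{2^*/2}r^{N-q}$. By \eqref{eq:BG}, we can fix $M=M(N,E,\tau)$ so that $\int_Zu\ge\frac\tau4r^{-q}\mm(B_r(y))$. Then $\mm(Z)\gtrsim r^N$ and $\int_Zu^{2^*}\gtrsim1$. Here and in the rest of Step 1, constants may depend on $N,E,\tau$.

So a family of pairs in $\mathcal C$ with disjoint sets $Z$ has at most $k_0=k_0(N,E,\tau)$ elements. Take a maximal such family $(x_i,\mu_i)$. If $(y,r)\in\mathcal C$, then $Z(y,r)$ meets some $Z(x_i,\mu_i)$. This forces $r\approx\mu_i$ and $\sfd(y,x_i)\lesssim\mu_i$, hence $r^{-q}\lesssim U_i(y)$.

Now let $u(y)\ge2\tau$ and define $r\le1$ by $u(y)=2\tau r^{-q}$. If $(y,r)\in\mathcal C$, then $u(y)\le\Lambda_0\max_iU_i(y)$ for a constant $\Lambda_0\ge1$. Otherwise, for a.e.\ such $y$, \eqref{eq:max} gives $u(y)\le C(N)r\mathcal M|\nabla u|(y)$. In that case $u(y)^{2^*}\le C(N)\tau^{2/q}(\mathcal M|\nabla u|(y))^2$. Therefore
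\begin{equation}\label{eq:L0}
\int_{\{u>\Lambda_0\max_iU_i\}}u^{2^*}\le(2\tau)^{2^*}+C(N)\tau^{2/q}E\le\kappa^{2^*},
\end{equation}
if $\tau=\tau(N,E)$ is small enough.

\smallskip
\noindent\textsc{Step 2}: \emph{removing interacting bubbles.}
Let $C_1=C_1(N,E)$ be the constant found in Step 3. If $\eps_{ij}>\omega(C_1\Lambda_0)$ for some $i\ne j$, then $U_j\lesssim U_i/\omega(C_1\Lambda_0)$ by Lemma \ref{lem:two}. We discard the $j$-th pair and enlarge $\Lambda_0$ accordingly, so that \eqref{eq:L0} still holds. After at most $k_0$ repetitions we have $\eps\le\omega(C_1\Lambda_0)$, and $\Lambda_0$ is bounded in terms of $N,E,\omega$.

\smallskip
\noindent\textsc{Step 3}: \emph{the choice of $\Lambda$.}
For any $\Lambda\in[\Lambda_0,C_1\Lambda_0]$ the first and last conditions in \eqref{eq:loc} hold. Since $T_i\gtrsim\mu_i^{-q}$ on $Z(x_i,\mu_i)$, Lemma \ref{lem:green} i) gives $w_i\gtrsim U_i$. It remains to prove the upper bound for $w_i$.

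Let $M_1>1$. For fixed $i$, the bands $\{\Lambda U_i/M_1<u\le M_1\Lambda U_i\}$ with $\Lambda=\Lambda_0M_1^{2l}$, $l=0,1,\dots$, are disjoint. So there is $l\le k_0(\sqrt EM_1)^{2^*}+1$ such that, for every $i$, the $L^{2^*}$-norm of $u$ on the $i$-th band is at most $1/M_1$. For this $\Lambda$ we write
\[
T_i^p\le f_1^p+f_2^p,\qquad f_1=\min\{u,\Lambda U_i/M_1\},\qquad f_2=T_i\one_{\{u>\Lambda U_i/M_1\}}.
\]
Above the band we have $T_i\le u/M_1$, so $\|f_2\|_{2^*}\le(1+\sqrt E)/M_1$. Lemma \ref{lem:green} ii), applied to $f_1$ and to $f_2$, gives
\[
w_i\le C(N,E)\big(M_1^{-1}+M_1^{1-p}\big)\Lambda U_i.
\]
We fix $M_1=M_1(N,E)$ so that the right side is at most $\Lambda U_i/(2k_0)$. The bound on $l$ then determines $C_1$.
\end{proof}

\subsection{The interaction estimate}
Take the pairs given by Lemma \ref{lem:loc}. Each $w_i$ is a profile at $(x_i,\mu_i)$, with coefficient $K_i=(T_i/w_i)^p$ and with a constant depending only on $N,E,\Lambda$. Let $\rho=u-\sum_iw_i$.

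\begin{proposition}\label{prop:int}
There is a choice of $\omega$, depending only on $N$ and $E$, such that if $\delta\coloneqq\Gamma(u)\le1$ then
\[
\eps+\|\rho\|_H^2+\sum_i\int U_i^p|\rho|+\sum_i\int|K_i-1|\,\d\nu_i\le C(N,E)\,\delta.
\]
\end{proposition}

\begin{proof}
In this proof constants depend on $N$, $E$ and an upper bound for $\Lambda$. We finitely many times require $\eps$ to be small in terms of these constants, and this defines $\omega$. The final constant depends only on $N$ and $E$, because $\Lambda\le\Lambda_*$.

\smallskip
\noindent\textsc{Step 1}: \emph{the remainder.}
We have $\rho=(u-G(u^p))+Gf$ with $f=u^p-\sum_jT_j^p$. Outside $\Omega$, the function $T_j$ corresponding to the largest $U_j$ equals $u$. Hence
\begin{equation}\label{eq:f}
|f|\le u^p\one_\Omega+\Lambda^p\sum_{j\ne l}\min\{U_j,U_l\}^p.
\end{equation}
Let $y=\|u\one_\Omega\|_{2^*}$. By \eqref{eq:dual} and \eqref{eq:two}, $\|\rho\|_H\le\delta+y^p+C\eps^{p/2}$. On $\Omega$ we have $\sum_iw_i\le u/2$ by \eqref{eq:loc}, so $y\le2\|\rho\|_H$. Since $y\le\kappa$, we get $y^p\le y/4\le\|\rho\|_H/2$. It follows that
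\begin{equation}\label{eq:rho}
y+\|\rho\|_H\lesssim\delta+\eps^{p/2}.
\end{equation}

A better bound holds in a weaker norm. Since $G(U_i^p)\lesssim U_i$, we have $\int U_i^p|\rho|\lesssim\delta+\int U_i|f|$. On $\Omega$ we have $U_iu^p\le u^{2^*}$. For $j\ne l$ we have
\[
U_i\min\{U_j,U_l\}^p\le\min\{U_j,U_l\}^{2^*}+\sum_{j'\ne i}(U_{j'}/U_i)^{s_0}U_i^{2^*},
\]
as one sees by distinguishing whether $U_i\le\min\{U_j,U_l\}$ or not. Recall that $s_0<\beta<p$. Then \eqref{eq:f}, \eqref{eq:rho} and \eqref{eq:two} give
\begin{equation}\label{eq:rho1}
\int U_i^p|\rho|\lesssim\delta+\eps^{s_0}.
\end{equation}

\smallskip
\noindent\textsc{Step 2}: \emph{Obata's inequality for $w_i$.}
Order the bubbles so that $\mu_1\le\dots\le\mu_k$. Fix $i$, and let $v$ and $Y$ be the functions attached to $w_i$. Put
\[
\xi=\frac{\rho+\sum_{j\ne i}w_j}{w_i}\ge-1,\qquad\zeta=\mu_i\,Yv^{-N}=\mu_i\,{\rm div}(v^{-N}\nabla v).
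\]
Then $K_i=\min\{1+\xi,\Lambda U_i/w_i\}^p$, where $2\le\Lambda U_i/w_i\lesssim1$. Consequently
\begin{equation}\label{eq:K}
|K_i-1|\lesssim|\xi|,\qquad|K_i-1-p\xi|\lesssim\min\{|\xi|,\xi^2\}\lesssim\Big(\frac\rho{U_i}\Big)^2+\sum_{j\ne i}\Big(\frac{U_j}{U_i}\Big)^{s_0}.
\end{equation}
We have $|\zeta|\lesssim U_i^{2^*}$ by \eqref{eq:vb}, and $\int(K_i-1)\zeta\ge0$ by Lemma \ref{lem:obata}. Also $\int(\rho/U_i)^2\d\nu_i\lesssim\|\rho\|_{2^*}^2$. Combining \eqref{eq:K} with \eqref{eq:rho}, \eqref{eq:rho1} and \eqref{eq:two}, we obtain
\begin{equation}\label{eq:key}
-\sum_{j\ne i}\int\frac{w_j}{w_i}\,\zeta\le C(\delta+\eps^{s_0}).
\end{equation}
By \eqref{eq:two}, the $j$-th integral is at most $C\eps_{ij}$ in absolute value.

\smallskip
\noindent\textsc{Step 3}: \emph{the sign of the interaction.}
We claim that
\begin{equation}\label{eq:sign}
-\int\frac{w_j}{w_i}\,\zeta\ge c\,\eps_{ij}\qquad\text{for }j>i.
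\end{equation}
Since $\mu_i\le\mu_j$, the ratio $\lambda=\mu_i/R_{ij}$ is at most $\eps^{1/2q}$. In particular $\lambda$ and $\mu_i$ are small. Moreover $R_j(x_i)\ge R_{ij}/2$, so $w_j(x_i)\approx\mu_i^{-q}\eps_{ij}$.

On $B=B_{R_{ij}/4}(x_i)$ we have $|\nabla w_j|\lesssim w_j(x_i)/R_{ij}$, and $\nu_i(\X\setminus B)\lesssim\lambda^N$. By \eqref{eq:ints}, \eqref{eq:two} and H\"older's inequality,
\begin{align*}
\int U_i^p|w_j-w_j(x_i)|&\lesssim w_j(x_i)\Big(\int_B\frac{R_i}{R_{ij}}U_i^p+\int_{\X\setminus B}U_i^p\Big)+\int_{\X\setminus B}\frac{U_j}{U_i}\,\d\nu_i\\
&\lesssim\eps_{ij}\big(\lambda+\lambda^2+\lambda^{N(1-1/s_0)}\big).
\end{align*}
To prove \eqref{eq:sign} it thus suffices to show that $-\int\zeta/w_i\gtrsim\mu_i^q$. Integration by parts gives
\[
-\int\frac\zeta{w_i}=q\mu_i\int v^{q-1-N}|\nabla v|^2=\frac{\mu_i}q\int v^{q-1}|\nabla w_i|^2.
\]
Choose $c_0\gtrsim1$ with $w_i\ge2c_0\mu_i^{-q}$ on $B_{\mu_i}(x_i)$. The function $\phi=(w_i-c_0\mu_i^{-q})_+$ is supported in $\{R_i\le C\mu_i\}$, where $v\approx\mu_i$. It satisfies $\|\phi\|_{2^*}\gtrsim1$ and $\|\phi\|_2\lesssim\mu_i$. As $\mu_i$ is small, \eqref{eq:sob} gives $\int|\nabla\phi|^2\gtrsim1$. This proves the required bound, and hence \eqref{eq:sign}.

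\smallskip
\noindent\textsc{Step 4}: \emph{conclusion.}
By \eqref{eq:key} and \eqref{eq:sign},
\[
\sum_{j>i}\eps_{ij}\lesssim\sum_{j<i}\eps_{ji}+\delta+\eps^{s_0}\qquad\text{for }i=1,\dots,k-1.
\]
Induction on $i$ gives $\eps\lesssim\delta+\eps^{s_0}$. Since $s_0>1$ and $\eps$ is small, $\eps\lesssim\delta$. The other bounds now follow from \eqref{eq:rho}, \eqref{eq:rho1}, \eqref{eq:K} and \eqref{eq:two}.
\end{proof}

\subsection{Proof of the main stability results}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $\delta=\Gamma(u)$. We may assume that $\delta$ is small in terms of $N$ and $E$, since otherwise both theorems hold with $k=0$.

By Proposition \ref{prop:int} we can apply Lemma \ref{lem:reg} to each $w_i$. We obtain profiles $\tilde w_i$ with $|\tilde K_i-1|\lesssim\delta$. Let $\tilde\rho=u-\sum_i\tilde w_i$. For $j\ne i$ we have $\int U_i^p|w_j-\tilde w_j|\lesssim\eps_{ij}$ by \eqref{eq:two}. Therefore
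\begin{equation}\label{eq:trho}
\|\tilde\rho\|_H^2+\sum_i\int U_i^p|\tilde\rho|\lesssim\delta.
\end{equation}
Proposition \ref{prop:one} gives pairs $(x_i',\ell_i)$ with $\|\tilde w_i-U_{x_i',\ell_i}\|_H\lesssim\delta^{1/N}$. Their interactions are comparable to the $\eps_{ij}$. Since $\delta^{1/2}\le\delta^{1/N}$, estimate \eqref{eq:A} holds for these pairs.

Let $\hat\theta_i=\int\tilde w_i^{2^*}$. By \eqref{eq:sob}, $\hat\theta_i^{2/2^*}\le\|\tilde w_i\|_H^2\le(1+C\delta)\hat\theta_i$. So $\theta_i=\max\{1,\hat\theta_i\}$ differs from $\hat\theta_i$ by $O(\delta)$. For $\Phi\in\mathcal F$, comparing $\sum_i\tilde w_i$ with its largest term gives
\[
\Big|\Phi(u)-\sum_i\Phi(\tilde w_i)\Big|\lesssim|\tilde\rho|^{2^*}+\sum_iU_i^p|\tilde\rho|+\sum_{i\ne j}U_i^pU_j.
\]
The integral of the right side is $O(\delta)$, by \eqref{eq:trho} and \eqref{eq:two}. Together with \eqref{eq:one} this yields
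\[
\Big|\int\Phi(u)\,\d\mm-\sum_i\theta_i\int\Phi(U_{\ell_i})\,\d\mm_N\Big|\lesssim\delta.
\]
By the layer cake formula, the supremum of the left side over $\mathcal F$ is the left side of \eqref{eq:B}, with $\ell_i$ in place of $\mu_i$.

Finally, the choice $\Phi(t)=t^{2^*}/2^*$ gives
\begin{equation}\label{eq:mass}
\sum_i\theta_i=\int u^{2^*}+O(\delta).
\end{equation}
Since $\int u^{2^*}=\langle u,G(u^p)\rangle_H\le E+\sqrt E\delta$, we get $k\le E+C\delta$. As $k$ is an integer and $\delta$ is small, $k\le E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{eq:dual} we have $\|G(u^p)\|_H\le1$. Hence $\|u\|_H\le2$ and
\[
\Gamma(u)^2=\|u\|_H^2-2+\|G(u^p)\|_H^2\le\|u\|_H^2-1.
\]
If $\Gamma(u)$ is not small, the two estimates hold with $\mu=1$. Otherwise we apply the theorems with $E=4$. By \eqref{eq:mass}, $k=1$ and $\theta_1=1+O(\Gamma(u))$. On the real line, $W_1$ is the $L^1$-distance between distribution functions. So the bound on $W_1$ is \eqref{eq:B} in the variable $t^{2^*}$.
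\end{proof}

\subsection{Optimality}\label{sec:opt}
Two examples show that, for every $E>1$, the powers of $\Gamma(u)$ in the first estimate of \eqref{eq:A} and in \eqref{eq:B} cannot be increased. Constants now depend only on $N$.

\medskip
\noindent\textsc{Example 1}:
Let $\eta>0$ be small. We consider two families of $\RCD(N-1,N)$ spaces, each with a coordinate $t$.
\begin{enumerate}[label=\alph*)]
\item For real $N>2$, the interval $[\eta,\pi]$ with the normalized measure $\sin^{N-1}(t)\,\d t$.
\item For integer $N\ge3$, the sphere with the metric $\d t^2+f(t)^2g_{\mathbb S^{N-1}}$, $t\in[\eta,\pi-\eta]$, and normalized volume.
\end{enumerate}
In b), $f$ is the convolution of $\min\{\sin(t-\eta),\frac12\sin t,\sin(t+\eta)\}$ with a smooth even kernel $\phi\ge0$, supported in $(-\eta/2,\eta/2)$ and such that $\int\phi(s)\cos s\,\d s=1$. This convolution preserves the solutions of $f''+f=0$. So the metric is round near the poles, and $f=\frac12\sin t$ on $[3\eta,\pi-3\eta]$. Moreover $f''+f\le0$, which implies $(f')^2+f^2\le1$. The sectional curvature is therefore at least $1$.

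Let $\bar u=U_{1/2}(t)$. It solves \eqref{eq:EL} for the operator $\partial_t^2+(N-1)\cot t\,\partial_t$. Hence $\varsigma=\bar u^p-L\bar u$ is a measure supported where $\min\{t,\pi-t\}\le3\eta$. In a) it is a Dirac mass at $\eta$. In b) it has density $A(N-1)\bar u'(f'/f-\cot t)$. Since $|\bar u'|\lesssim\eta$ on the support, in both cases $|\varsigma|(\X)\lesssim\eta^N$.

The function $w=G(\bar u^p)$ is comparable to $1$, and $w-\bar u=G\varsigma$. Thus
\[
\|w-\bar u\|_1\le|\varsigma|(\X)\lesssim\eta^N,\qquad\|w-\bar u\|_H^2=\int(w-\bar u)\,\d\varsigma\lesssim\eta^N.
\]
So $w$ is a profile at scale $\mu=1$ with $\int|K-1|\lesssim\eta^N$. Lemma \ref{lem:reg} gives $u_\eta>0$ with
\[
\Gamma(u_\eta)\lesssim\eta^N,\qquad\|u_\eta-\bar u\|_H\lesssim\eta^{N/2}=o(\eta),\qquad\|u_\eta\|_H\to1.
\]

We claim that the distance from $u_\eta$ to every sum of bubbles is at least $c\eta$, and hence at least $c'\,\Gamma(u_\eta)^{1/N}$. Otherwise, along a sequence $\eta\to0$, some sum of bubbles is $o(\eta)$-close to $\bar u$ in $H$. By \eqref{eq:BG} each bubble has $L^{2^*}$-norm at least $1$. Since $\|\bar u\|_{2^*}\to1$, the sum consists of a single bubble $U_{x,\mu}$.

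The function $P$ equals $\frac54$ for $\bar u$ and $\frac12(\mu+\mu^{-1})$ for $U_{x,\mu}$. It is a smooth function of the value and of the gradient. Evaluating it at a point where both differ by $o(\eta)$, we find $\mu=\frac12+o(\eta)$. It follows that
\begin{equation}\label{eq:cos}
\|\cos\sfd(x,\cdot)-\cos t\|_2=o(\eta).
\end{equation}
Both functions are $1$-Lipschitz, so by \eqref{eq:BG} their difference tends to zero uniformly. Evaluating at $x$ gives $t(x)\to0$.

In a), we then have $\sfd(x,\cdot)\le t-\eta$ on $\{1\le t\le2\}$. In b) we have $f\le t-\eta$, so distances are at most the Euclidean ones in polar coordinates with radius $t-\eta$. By the cosine law, $\sfd(x,y)\le t(y)-\eta$ whenever $1\le t(y)\le2$ and $y$ makes an angle at most $\pi/3$ with $x$ at the pole. In both cases $\cos\sfd(x,\cdot)-\cos t\gtrsim\eta$ on a set of measure $\gtrsim1$. This contradicts \eqref{eq:cos}.

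\medskip
\noindent\textsc{Example 2}:
On any of our spaces let $u=1+\delta$, so that $\Gamma(u)\approx\delta$. Suppose that the left side of \eqref{eq:B} is $o(\delta)$ for some $\theta_i\ge1$ and $\mu_i$. Then $\sum_i\theta_i=(1+\delta)^{2^*}+o(\delta)$, so $k=1$ and $\theta_1-1\gtrsim\delta$. The range $t>1+\delta$ forces $\mu_1\to1$. Hence $U_{\mu_1}>\frac12$ eventually, and the integrand equals $(\theta_1-1)t^p$ for $t<\frac12$. This is a contradiction, so the linear rate is optimal.

\medskip
\noindent\textbf{Notations}: $\|\cdot\|_r$ is the norm of $L^r(\mm)$, and $\langle\cdot,\cdot\rangle_H$ is the scalar product associated with \eqref{eq:sob}. The space $H^{-1}$ carries the dual norm. The norm of a tensor is the Hilbert--Schmidt norm. The symbol $\boldsymbol\Delta$ denotes the measure-valued Laplacian, $f_\sharp\mm$ the push-forward of $\mm$ by $f$, and $W_1$ the $1$-Wasserstein distance.

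\end{document}
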